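# Balanced Composition and the Communication Exponent of Read-Once Formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two players can evaluate a complete binary AND–OR tree with $n$ leaves using $O(n^\alpha)$ bits of randomized communication, where $\alpha=\log_2\frac{1+\sqrt{33}}4\approx0.7537$. For read-once formulas of arbitrary shape, the best lower bound we know of is the $\Omega(\sqrt n)$ bound of Jain, Klauck and Zhang (2009). We close the gap between these exponents. Every read-once formula $f$ on $n$ variables satisfies
$$\max\bigl\{R(f(x\wedge y)),\,R(f(x\vee y))\bigr\}\ \ge\ \frac{n^\alpha}{(\log n)^{O(1)}}.$$
The proof starts from a sharp power envelope for a recursion on composition trees, attained at the balanced split. We carry it over to communication through a sensitivity measure for protocols, which decreases in proportion to the fan-in whenever a layer of wide gates is removed.

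## 1 Introduction

Let $f:\{0,1\}^n\to\{0,1\}$ be given by a formula over AND, OR and NOT in which each variable occurs once. Alice holds $x\in\{0,1\}^n$, Bob holds $y\in\{0,1\}^n$, and they wish to compute
$$f^\wedge(x,y)=f(x_1\wedge y_1,\dots,x_n\wedge y_n)\quad\text{or}\quad f^\vee(x,y)=f(x_1\vee y_1,\dots,x_n\vee y_n).$$
Write $R_\varepsilon$ for public-coin communication complexity with error $\varepsilon$, and $R=R_{1/3}$. One of the two problems may be trivial, as $\mathrm{AND}_n^\wedge$ is, so one studies the harder of them. For a formula without negations there is also a single natural problem $f^\star$, in which a leaf becomes $x_i\wedge y_i$ if its parent is an OR gate and $x_i\vee y_i$ otherwise. In both settings the question is: *how cheap can the shape of a formula make its evaluation?*

Shallow formulas are expensive. A single gate gives set disjointness, which needs $\Omega(n)$ bits [14, 17], and the same holds for the two-level tribes function [13]. At depth $d$, Leonardos and Saks [15] proved the bound $\Omega(n/8^d)$, and Jayram, Kopparty and Raghavendra [12] independently proved $n/2^{O(d\log d)}$. These bounds become trivial at logarithmic depth. Jain, Klauck and Zhang [11] obtained the depth-independent bound $\Omega(\sqrt n)$.

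The cheapest known examples have exponent
$$\alpha=\log_2\lambda\approx0.7537,\qquad \lambda=\frac{1+\sqrt{33}}4 .$$
They are the complete binary alternating trees, evaluated by randomized pruning [18, 20]. Göös and Jayram [7] showed that this protocol is optimal for these particular trees, up to logarithmic factors. For general formulas the exponent remained between $1/2$ and $\alpha$. We show that it equals $\alpha$.

**Theorem 1.1.** *There is an absolute constant $K$ such that every read-once formula $f$ on $n\ge2$ variables satisfies*
$$\max\{R(f^\wedge),R(f^\vee)\}=\Omega\bigl(n^\alpha/(\log n)^K\bigr).$$
*If $f$ has no negations, the same bound holds for $R(f^\star)$.*

Our starting point is an idea from the work of Liu, Chen, Jiang and Wang [16] on stepsize schedules. They describe a composition tree by a homogeneous, nonassociative join. They then control all tree shapes at once through local inequalities, among them a power envelope that is tight at the balanced split [16, Appendix D.1]. We prove an envelope of this kind for formula evaluation, where a node carries two costs and the inequality runs in the opposite direction.

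**Contributions.** Theorem 1.1 rests on three results.

*A balanced power envelope.* A suitable power of the form $4ab-a^2-b^2$ is superadditive under the join of two cost pairs. This gives the query lower bound $(1-2\varepsilon)n^\alpha$ for every tree (Section 3).

*A composable cost for protocols.* We define a Hellinger block sensitivity. It is controlled by communication, it drops by a factor $\Omega(t)$ when a bottom layer of fan-in $t$ is removed, and it bounds the query complexity of an outer function (Section 4).

*A decomposition of arbitrary trees.* Peeling a formula from below produces either enough wide gates to pay for the discarded leaves, or a thin band in which inner products can be computed (Section 5).

**Tightness.** Complete alternating trees and their restrictions have protocols of cost $O(n^\alpha)$ for all three problems. The exponent in Theorem 1.1 is therefore optimal. We do not remove the polylogarithmic factor.

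**Positioning.** The query analogue of Theorem 1.1 was conjectured by Saks and Wigderson [18]. Their broader conjecture for all Boolean functions is false [2]. For read-once formulas, Heiman and Wigderson [10] proved the exponent $0.51$, and Amano [1] reached $0.746$ by a computer-assisted argument. Santha [19] treated bounded error for a class that includes complete trees. The title of a recent preprint of Ben Daniel [5] announces the Saks–Wigderson exponent for read-once threshold formulas. We have not checked or used that argument, and we claim no priority for the query exponent in Corollary 3.2.

Our main result is the communication bound, which does not follow from a query bound by the randomized lifting theorems [6, 9]. Those theorems replace each variable by a gadget that grows with $n$. Here each player has only one bit per leaf.

## 2 From Formulas to a Two-Cost Recursion

**Restrictions.** We write formulas as binary trees with negations at the leaves, and $|f|$ is the number of leaves. The *neutral* input value of a gate is $1$ for AND and $0$ for OR. We *restrict* a formula to a nonempty set of leaves by fixing each maximal subtree that avoids the set to the neutral value of its parent.

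At least half of the leaves have the same sign, and negating all leaves interchanges $f^\wedge$ and $f^\vee$ up to complementing the inputs. We may thus assume that there are no negations. The formula $F\circ h$ has a separate copy of $h$ at each leaf of $F$.

**The join.** Following [18], we let the cost of reading a variable depend on its value. A leaf has cost pair $(a,b)$ if reading it costs $a$ when its value is neutral for its parent, and $b$ otherwise. All pairs will lie in the cone
$$\mathcal C=\{(a,b):\ a>0,\ a/2\le b\le 2a\}.$$
Two sibling leaves with pairs $(a_1,b_1)$ and $(a_2,b_2)$ are *regular* if $b_1\le a_1+b_2$ and $b_2\le a_2+b_1$. Their join $(A,B)$ is then
$$A=a_1+a_2,\qquad B=\frac{a_1b_1+a_2b_2+a_1a_2}{a_1+a_2}.\tag{1}$$
Otherwise they are *lopsided*. We number them so that $b_2>a_2+b_1$, and put
$$A=a_2+u,\qquad B=b_2-a_1+u,\qquad\text{where } u>0 \text{ solves } u(u+b_2-b_1-a_1)=a_1a_2.\tag{2}$$
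Rule (1) is that of Saks and Wigderson. Rule (2) adjusts their simulation to unbalanced gates, in the spirit of [1, 10].

**Lemma 2.1.** *The join of two pairs in $\mathcal C$ lies in $\mathcal C$. Replace a gate on two leaves by one variable, costing $A$ at the gate's neutral value and $B$ at the other value. Then every randomized decision tree for the old formula yields one for the new formula, with no increase in error or in worst-case expected cost.*

## 3 The Balanced Power Envelope

Since $2\lambda^2=\lambda+4$, two copies of $(a,b)=(\lambda,2)$ join to $\lambda\cdot(b,a)$. Doubling the number of leaves can therefore multiply the costs by exactly $\lambda$. To compare this with every other split, define
$$Q(a,b)=4ab-a^2-b^2=2ab-(a-b)^2=3a^2-(2a-b)^2,\qquad\theta=\frac1{2\alpha}.$$
The form $Q$ is symmetric, and it is positive on $\mathcal C$.

**Theorem 3.1.** *The join of any two pairs in $\mathcal C$ satisfies*
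$$Q(A,B)^\theta\ \ge\ Q(a_1,b_1)^\theta+Q(a_2,b_2)^\theta .$$
*Equality holds for two copies of $(\lambda,2)$.*

The proof uses Hölder's inequality to replace the powers by a weighted sum of quadratic forms. For regular pairs, Cauchy–Schwarz then eliminates $b_1$ and $b_2$, leaving a condition on the split ratio alone. Appendix B gives the details.

**Corollary 3.2.** *A randomized decision tree that computes a read-once formula on $n$ variables with error $\varepsilon$ makes at least $(1-2\varepsilon)n^\alpha$ expected queries on some input.*

*Proof.* Start from the pairs $(1,1)$, where $Q=2$, and contract all gates by Lemma 2.1. A change of gate type swaps the two coordinates, which preserves $Q$ and $\mathcal C$. By Theorem 3.1, the last variable has costs with $2AB\ge Q(A,B)\ge2n^{2\alpha}$. It must be read with probability at least $1-2\varepsilon$, and $\max\{A,B\}\ge n^\alpha$. ∎

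## 4 Protocol Sensitivity under Composition

A protocol $P$ may use public and private coins. Let $P_w$ be the joint law of its public coins and transcript on input $w$. Together these determine the output.

We use the Hellinger metric $H(\mu,\nu)=\|\sqrt\mu-\sqrt\nu\|_2$ and measure information in nats. Recall that $H^2$ is jointly convex and that $\mathrm{TV}^2\le H^2\le\mathrm{KL}$. Given the public coins, the probability of a transcript factors as $\varphi(x)\psi(y)$. This yields the cut-and-paste identity [4]
$$H(P_{x,y},P_{x',y'})=H(P_{x',y},P_{x,y'}).\tag{3}$$

Let $w^J$ be $w$ with the bits in $J$ flipped. Define
$$S_q(P)=\max\ \sum_jH^2\bigl(P_w,P_{w^{J_j}}\bigr).$$
The maximum is over inputs $w$, a player, and disjoint sets $J_1,J_2,\dots$ of that player's bits, each of size at most $q$.

Fixing input bits cannot increase $S_q$. A protocol with error $1/10$ for a nonconstant function has $S_q\ge(4/5)^2>1/2$, since some single flip changes the answer.

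A short protocol can be very sensitive, for instance by announcing a parity. One layer of constant fan-in removes this obstruction.

**Proposition 4.1.** *Let $F$ be any Boolean function. A $C$-bit protocol for $(F\circ\mathrm{OR}_8)^\wedge$ yields a $C$-bit protocol $P'$ for $F^\wedge$, with no larger error, such that $S_q(P')\le256q^2C$ for all $q$.*

From then on, wide gates reduce sensitivity at a rate independent of $q$.

**Proposition 4.2.** *Let $F$ be any Boolean function and $\ell\ge2$. A protocol $P$ for $(F\circ\mathrm{OR}_{3\ell})^\wedge$ yields protocols $P'$ for each of $F^\wedge$ and $F^\vee$, with no larger communication or error, such that*
$$S_q(P')\le\frac{72}{\ell-1}\,S_q(P).$$

By De Morgan's laws, both propositions also hold with OR and AND, and $\wedge$ and $\vee$, interchanged. Their proofs use sets of fixed size, as in [17], and a symmetric gadget containing both the AND and the OR pattern, as in [8].

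The last step returns to decision trees. Call
$$(z_1\wedge z_2)\vee(z_3\wedge z_4)\qquad\text{and}\qquad(z_1\vee z_2)\wedge(z_3\vee z_4)$$
the *crossing* formulas. Each restricts to both $\mathrm{AND}_2$ and $\mathrm{OR}_2$. With $c$ the constant of Theorem D.2 below, set
$$L=\lceil c\log_2n\rceil,\qquad d=2\lceil\log_2(L+2)\rceil+1,\qquad q=2^d=O(\log^2n).\tag{4}$$
Write $R^{\rm dt}$ for randomized query complexity with error $1/3$.

**Proposition 4.3.** *Let $n$ be large, let $F$ be a nonconstant function of at most $n$ bits, and let $T=h_1\circ\dots\circ h_d$ with each $h_i$ crossing. If $P$ computes $(F\circ T)^\wedge$ with error $1/10$ and at most $n+1$ bits, then*
$$R^{\rm dt}(F)\le S_q(P)\,(\log n)^{O(1)}.$$

## 5 The Communication Bound for Arbitrary Trees

The preceding results need uniform bottom layers. Every tree provides them after a restriction.

**Lemma 5.1.** *Let $f$ be a read-once formula with $k$ leaves. In each case below, $F$ is a read-once formula.*

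*(a) If $k\ge48^2$, then $f$ restricts to $F\circ\mathrm{OR}_{48}$ or $F\circ\mathrm{AND}_{48}$, with $|F|=\Omega(k)$.*

*(b) If $\ell\ge2$ and $k\ge6\ell$, then $f$ restricts to $F\circ h$, with $|F|\ge k/(144\ell)$, where $h$ is $\mathrm{OR}_{3\ell}$, $\mathrm{AND}_{3\ell}$ or crossing.*

*(c) If $k\ge2$, there is an $F$ with $|F|\ge k/12$ such that both $F^\wedge$ and $F^\vee$ arise from $f^\star$ by fixing input bits.*

**Proof of Theorem 1.1.** By Lemma 5.1(c), it suffices to prove the first assertion. We may assume that $n$ is large. Fix the parameters (4) and put
$$C=\max\{R_{1/10}(f^\wedge),R_{1/10}(f^\vee)\}\le n+1.$$
Let $\sigma(F)$ be the infimum of those $S$ for which both $F^\wedge$ and $F^\vee$ have $C$-bit protocols with error $1/10$ and $S_q\le S$.

*Initialization.* Take $F_0$ from Lemma 5.1(a). Since $48=6\cdot8$, we can apply Proposition 4.1 and then Proposition 4.2 with $\ell=2$. This gives
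$$|F_0|=\Omega(n),\qquad\sigma(F_0)=O(q^2C).\tag{5}$$

*Peeling.* Since $\alpha<1$, there is an absolute constant $\ell$ such that, with $D=144\ell$,
$$(\ell-1)/72\ \ge\ 2D^\alpha .$$
Apply Lemma 5.1(b) repeatedly. We obtain $F_0,F_1,\dots,F_e$ such that $F_{j-1}$ restricts to $F_j\circ h_j$, $|F_j|\ge|F_{j-1}|/D$, and $|F_e|<6\ell$. Call step $j$ *crossing* if $h_j$ is crossing, and *wide* otherwise.

Normalize by the power envelope, setting $\rho_j=\sigma(F_j)/|F_j|^\alpha$. Proposition 4.2 gives $\rho_j\le\rho_{j-1}/2$ at a wide step. At a crossing step $F_j$ is a restriction of $F_{j-1}$, so $\rho_j\le D\rho_{j-1}$.

Divide the steps into consecutive epochs, each ending at its $d$-th crossing step, followed by a remainder with fewer than $d$ crossing steps. An epoch is *long* if it has at least $d\log_2D$ wide steps. Across a long epoch, $\rho$ does not increase.

*Case 1: every epoch is long.* Then $D^d\rho_0\ge\rho_e\ge1/(12\ell)$.

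*Case 2: some epoch is not long.* Let the first such epoch lead from $F_i$ to $F_j$. Then $\rho_i\le\rho_0$ and $j-i\le d(1+\log_2D)$, so $|F_j|\ge2^{-O(d)}|F_i|$.

Restrict every wide gate of this epoch to one input. This shows that $F_i$ restricts to $F_j\circ T$, where $T$ is a composition of $d$ crossing formulas. By Corollary 3.2 and Proposition 4.3,
$$\tfrac13|F_j|^\alpha\le R^{\rm dt}(F_j)\le\sigma(F_i)(\log n)^{O(1)}.$$
Hence $\rho_0\ge\rho_i\ge2^{-O(d)}(\log n)^{-O(1)}$.

Since $d=O(\log\log n)$, both cases give $\rho_0\ge(\log n)^{-O(1)}$. By (5), $C\ge n^\alpha/(\log n)^{O(1)}$. Changing the error from $1/10$ to $1/3$ costs a constant factor. ∎

## 6 Discussion and Conclusion

Among read-once formulas of a given size, the complete alternating tree minimizes randomized communication up to a polylogarithmic factor. The power envelope rules out a cheaper shape in the upper part of the formula. In the lower part, wide gates contribute almost linearly in their fan-in, and the gap between the exponents $1$ and $\alpha$ pays for making the layers uniform.

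Our constant $K$ is large, and we have not optimized it. We leave open whether $K=0$ is possible, and whether the communication bound extends to formulas with threshold gates.

## AI use and reproducibility statement

This paper was written by an AI system. The proofs have not been formally verified, and none depends on a computer calculation. Apart from standard facts, the lower bound imports only the two theorems stated in Appendix D.

## Appendix: proof roadmap

| Statement | Location and method |
|---|---|
| Lemma 2.1 | Appendix A: hiding one variable in a gate |
| Theorem 3.1 | Appendix B: explicit Hölder weights |
| Propositions 4.1 and 4.2 | Appendix C: symmetrization and cut-and-paste |
| Proposition 4.3 | Appendix D: external information, compression and lifting |
| Lemma 5.1 | Appendix E: grouping leaves |

## A Contracting a gate

Put $(p_1,p_2)=(a_1,a_2)/A$ in the regular case and $(p_1,p_2)=(u,a_2)/A$ in the lopsided case. We claim that, for $\{i,j\}=\{1,2\}$,
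$$p_iA\le a_i,\qquad p_iB\le p_ib_i+p_ja_i,\qquad B\le p_1b_1+p_2b_2+p_ja_i.\tag{6}$$

*Regular pairs.* The first and third relations are equalities, and the second is equivalent to $b_j\le a_j+b_i$. Substituting $a_i/2\le b_i\le2a_i$ in (1) gives $A/2\le B\le2A$.

*Lopsided pairs.* The left side of the equation for $u$ vanishes at $0$ and exceeds $a_1a_2$ at $a_1$. Hence $0<u<a_1$. From (2),
$$u(B-b_1)=a_1a_2,\qquad AB=ub_1+a_2b_2+ua_2,\qquad B<b_2.\tag{7}$$
Together with $u<a_1$, these give (6). They also give $A/2\le b_1+a_2<B<b_2\le2A$.

*The simulation.* By duality, let the gate be $z=z_1\wedge z_2$. Choose $i$ with probability $p_i$, set $z_i=z$, set the other input to $1$, and run the old tree. The error does not increase, and all other variables cost the same as in the simulated run.

Fix those variables and the old tree's coins. If $z=1$, each $z_i$ that is read costs $a_i$ in the old tree and $p_iA$ in expectation in the new one.

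If $z=0$, the two possible runs agree until one of $z_1,z_2$ is read, say $z_i$. (If neither is read, there is nothing to compare.) Suppose the run with $z_i=1$ never reads $z_j$. Then the new expected cost is $p_iB$, and the old one is at least $p_ib_i+p_ja_i$. Otherwise the new cost is $B$, and the old one is at least $p_ib_i+p_j(a_i+b_j)$. In each case (6) applies. ∎

## B Proof of the power envelope

Write $Q=Q(A,B)$, $Q_i=Q(a_i,b_i)$ and
$$\gamma=\frac\theta{1-\theta}=\frac1{2\alpha-1}\in(1.95,\,2).$$
For $\xi,\eta>0$, Hölder's inequality gives
$$Q_1^\theta+Q_2^\theta\le(Q_1/\xi+Q_2/\eta)^\theta(\xi^\gamma+\eta^\gamma)^{1-\theta}.$$
It therefore suffices to find $\xi,\eta\in(0,1)$ with
$$\xi^\gamma+\eta^\gamma\le1\tag{8}$$
and
$$Q\ge Q_1/\xi+Q_2/\eta.\tag{9}$$

### B.1 A criterion for regular pairs

Scale so that $a_1=t$ and $a_2=\bar t=1-t$, and put $\delta_i=2a_i-b_i$. Then $2A-B=t\delta_1+\bar t\delta_2+3t\bar t$, so
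$$Q-\frac{Q_1}\xi-\frac{Q_2}\eta=3\Bigl(1-\frac{t^2}\xi-\frac{\bar t^2}\eta\Bigr)+\frac{\delta_1^2}\xi+\frac{\delta_2^2}\eta-(t\delta_1+\bar t\delta_2+3t\bar t)^2.$$
Let $M=1-t^2\xi-\bar t^2\eta>0$. By Cauchy–Schwarz, the last square is at most $\delta_1^2/\xi+\delta_2^2/\eta+9t^2\bar t^2/M$. Thus (9) holds whenever
$$M\,(1-t^2/\xi-\bar t^2/\eta)\ge3t^2\bar t^2.$$
Expand this using $1-2t^2-2\bar t^2+t^4+\bar t^4=2t^2\bar t^2$, and multiply by $\xi\eta/(t\bar t)^2$. It becomes
$$\xi^2-\xi\eta+\eta^2\ \ge\ \eta\Bigl(\frac{1-\xi}{\bar t}\Bigr)^2+\xi\Bigl(\frac{1-\eta}t\Bigr)^2.\tag{10}$$

### B.2 Regular pairs with $1/5\le t\le4/5$

Define $v\in(0,1)$ and the weights by
$$\frac{v^2(2-v)}{3(1-v)^2}=t\bar t,\qquad\xi=1-\bar t(1-v),\qquad\eta=1-t(1-v).$$
Then $\xi+\eta=1+v$ and $\xi\eta=v+v^2(2-v)/3$. Both sides of (10) equal $(1-v)^2(1+v)$, and
$$\xi^2+\eta^2=1-v^2(1-2v)/3.\tag{11}$$

The function defining $v$ is increasing. It equals $5/36$ at $1/3$, and it equals $1/4$ at $v_0=1-1/\lambda$. Since $4/25\le t\bar t\le1/4$, we have $1/3<v\le v_0$.

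The right side of (11) increases for $v\ge1/3$, so it is largest at the balanced split. There $\xi=\eta=2/\lambda^2=2^{-1/\gamma}$. As $\gamma<2$, the power mean inequality gives
$$\xi^\gamma+\eta^\gamma\le2\Bigl(\frac{\xi^2+\eta^2}2\Bigr)^{\gamma/2}\le1.$$

### B.3 Weights for the remaining cases

With $r=a_1/a_2$, take
$$\xi=\frac{12r}{4+15r},\qquad\eta=\frac5{5+2r}.$$
For $0\le z\le1$, weighted AM–GM gives $z^\gamma\le z^{1.95}\le(z+19z^2)/20$. So (8) follows from $\xi(1+19\xi)\le(1-\eta)(20+19\eta)$. After clearing denominators, this reads
$$2520-12890r+19419r^2+3168r^3\ge0.$$
It holds for all $r>0$, because $12890^2<4\cdot2520\cdot19419$.

For a regular pair not covered by B.2, symmetry lets us assume $r\le1/4$. Here $t=r/(1+r)$. The difference of the two sides of (10), multiplied by $(4+15r)^2(5+2r)^2$, equals
$$48r+r^2\bigl(756-2332r-789r^2-90r^3\bigr).$$
This is positive for $0<r\le1/4$.

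### B.4 Lopsided pairs

Keep the weights of B.3, and scale so that $a_2=1$ and $a_1=r$. Write $s=b_2-b_1>1$ and $b_1=(2-\delta)r$, where $\delta\ge0$. Then
$$Q_1=r^2(3-\delta^2),\qquad Q_2=(4s-1-s^2)+(4-2s)b_1-b_1^2.$$
By (7) and $B-A=b_2-1-r$,
$$Q-Q_2=2u(1+b_1)+2r(s+b_1-1)-r^2.$$
Moreover $u=r/(u+s-r)\ge r/s$. Since $1/\xi=\frac54+\frac1{3r}$ and $1/\eta=1+\frac{2r}5$, we obtain
$$\begin{aligned}\frac1r\Bigl(Q-\frac{Q_1}\xi-\frac{Q_2}\eta\Bigr)\ \ge\ &\Bigl[\frac2s+\frac{2s+2s^2-13}5\Bigr]+b_1\Bigl[\frac2s+\frac{4s+2}5\Bigr]\\&+\Bigl[\frac{\delta^2}3+\frac{2b_1^2}5\Bigr]-r\,\frac{19-5\delta^2}4 .\end{aligned}$$
We bound each bracket by AM–GM.

- Using $s^2\ge2s-1$, the first is at least $2\sqrt{2.4}-3>0$.
- The second is at least $2\sqrt{1.6}+0.4>2.9$.
- The third is at least $2\sqrt{2/15}\,\delta b_1\ge0.73\,\delta b_1$.

The whole expression is therefore at least
$$r\bigl[(2.9+0.73\delta)(2-\delta)-4.75+1.25\delta^2\bigr]=r\bigl(1.05-1.44\delta+0.52\delta^2\bigr).$$
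The quadratic has discriminant $2.0736-2.184<0$, so (9) holds.

Finally, the equality assertion follows from $Q(\lambda b,\lambda a)=\lambda^2Q(a,b)$ and $\lambda^{2\theta}=2$. ∎

## C Removing a layer of gates

### C.1 Moves between pairs of sets

An input to $k$ copies of $\mathrm{OR}_t^\wedge$ is a pair $(x,y)$ of $k$-tuples of subsets of $[t]$. Assume $\ell\ge2$ and $t\ge2\ell+1$. For $v\in\{0,1\}^k$, let
$$W_v=\{(x,y):\ |x_i|=|y_i|=\ell\ \text{ and }\ |x_i\cap y_i|=v_i\ \text{ for all }i\}.$$
The group that permutes $[t]$ independently at each gate acts transitively on $W_v$.

For $J\subseteq[k]$, a *$J$-move* goes from a point of some $W_v$ to a point of some $W_{v'}$. In it, one player exchanges at most one element of their set at each gate in $J$, and nothing else changes. The move is *internal* if $v'=v$.

**Lemma C.1.** *Let $\Delta$ be a pseudometric on inputs that satisfies the identity (3). If every internal $J$-move in $W_v$ has length at most $\epsilon$, then every $J$-move starting in $W_v$ has length at most $3\epsilon$.*

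*Proof.* Let Alice move from $(x,y)$ to $(x',y)$. We construct $y'$ gate by gate. Where the intersection size is unchanged, put $y_i'=y_i$. At any other gate, Alice adds some element $j$.

- If $v_i=0$, then $j\in y_i$. Replace $j$ in $y_i$ by an element outside $x_i\cup y_i$.
- If $v_i=1$, Alice removes the common element and $j\notin y_i$. Replace an element of $y_i\setminus x_i$ by $j$.

Both $(x,y')$ and $(x',y')$ lie in $W_v$, so $(x,y)\to(x,y')\to(x',y')$ consists of two internal moves. By (3),
$$\Delta\bigl((x',y),(x,y')\bigr)=\Delta\bigl((x,y),(x',y')\bigr)\le2\epsilon.$$
The triangle inequality through $(x,y')$ finishes the proof. ∎

### C.2 Proof of Proposition 4.1

Take $t=8$ and $\ell=2$. Independently at each gate $i$, the public coins select a uniform permutation $\pi_i$ and a uniformly random player as *chooser*.

The chooser privately draws a uniform $Z_i=(j,s)\in\{1,2\}\times\{5,6\}$, and takes the set $\{j,s\}$ on input $1$ and $\{j+2,s\}$ on input $0$. The other player takes $\{1,2\}$ on input $1$ and $\{7,8\}$ on input $0$. The intersection size is the AND of the two bits. The protocol $P'$ applies the permutations and runs the given protocol.

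Fix an input $w$ of $P'$ and a set $J$ of at most $q$ gates, with values $v\in\{0,1\}^J$. Let $I_J$ be the mutual information between $Z_J$ and the transcript, given all public coins.

Generating the gates outside $J$ from $w$ defines a protocol $G$ whose inputs are the sets at the gates in $J$. Put
$$\Delta(p,p')^2=\mathbb E_\pi H^2(G_{\pi p},G_{\pi p'}),$$
where $\pi$ consists of independent uniform permutations at those gates. This is a permutation-invariant pseudometric satisfying (3).

*Internal moves.* Consider an internal move in $W_v$ that changes only gate $i$. For a given mover, it has one of two forms up to permutation: it exchanges two elements outside the other player's set, or $v_i=1$ and it relocates the common element. If the mover is the chooser, changing $s$ realizes the first form and changing $j$ realizes the second.

For four distributions with mean $\bar\mu$,
$$\tfrac14\sum_z\mathrm{KL}(\mu_z\|\bar\mu)\ge\tfrac14\sum_zH^2(\mu_z,\bar\mu)\ge\tfrac18\max_{z,z'}H^2(\mu_z,\mu_{z'}).$$
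Apply this conditionally on $Z_{J\setminus\{i\}}$ and on the choosers and permutations in $J$, and then average. The mover is the chooser with probability $1/2$. So the information about $Z_i$, given $Z_{J\setminus\{i\}}$ and the public coins, is at least $1/16$ of the squared length of the move.

By the chain rule, that information is at most $I_J$. Changing one gate at a time, every internal $J$-move in $W_v$ has length at most $4q\sqrt{I_J}$.

*Flipping bits.* Flip one player's bits on $J$, keeping the choosers and $Z_J$ fixed. Where that player is the chooser, one element changes. Elsewhere $\{1,2\}$ and $\{7,8\}$ are interchanged, which takes two exchanges. Let the first exchange involve an element of $\{1,2\}$ outside the chooser's set, so that it preserves the intersection.

The whole change is then an internal $J$-move followed by a $J$-move. By Lemma C.1, its length is at most $16q\sqrt{I_J}$. Convexity gives
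$$H^2(P'_w,P'_{w^J})\le256q^2I_J.$$
For disjoint sets $J_j$, the variables $Z_{J_j}$ are independent. Hence $\sum_jI_{J_j}$ is at most the entropy of the transcript given the public coins, which is at most $C$. ∎

### C.3 Proof of Proposition 4.2

Take $t=3\ell$. At each gate, Alice encodes $0$ and $1$ by $\{1,4\}$ and $\{2,4\}$. Bob encodes $0$ and $1$ by

- $\{3,5\}$ and $\{2,5\}$ to compute $F^\wedge$;
- $\{2,3\}$ and $\{1,2\}$ to compute $F^\vee$.

Each player adds $\ell-2$ further fixed elements used nowhere else. The intersection size is then the AND, respectively the OR, of the two bits. The protocol $P'$ applies public independent uniform permutations $\pi$ at the gates and runs $P$.

Put $\Delta(p,p')^2=\mathbb E_\pi H^2(P_{\pi p},P_{\pi p'})$. Then $H(P'_w,P'_{w'})$ is the $\Delta$-distance between the encodings of $w$ and $w'$. Fix $w$, with encoding $p\in W_v$, and disjoint sets $J_j$ of at most $q$ gates.

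A *$J$-extension* adds at most one element at each gate of $J$, all to the same player's sets. Let $\epsilon_j$ be the largest distance from a point of $W_v$ to one of its $J_j$-extensions. By transitivity, this maximum is attained at $p$.

An added element lies either in the other player's set only, or in neither set. Each of these classes has at least $\ell-1$ elements, and the stabilizer of $p$ is transitive on each. So $p$ has $\ell-1$ extensions at distance $\epsilon_j$ that flip pairwise disjoint sets of at most $q$ bits. Extensions for different $j$ involve different gates.

Apply the definition of $S_q(P)$ at $\pi p$, once for each player, and average over $\pi$. This gives
$$(\ell-1)\sum_j\epsilon_j^2\le2S_q(P).$$
The endpoints of an internal $J_j$-move in $W_v$ have a common extension, namely their union. Such a move thus has length at most $2\epsilon_j$. Flipping one player's bits on $J_j$ is a $J_j$-move, so by Lemma C.1 its length is at most $6\epsilon_j$. Summing the squares gives $72S_q(P)/(\ell-1)$. ∎

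## D From sensitivity to decision trees

We use two published results in the following forms. The *external information* of a protocol under an input distribution is the mutual information between the input pair and $\Pi$, where $\Pi$ consists of the public coins and the transcript.

**Theorem D.1 (compression [3]).** *Fix $\delta>0$. Under any input distribution, a protocol with communication $C\ge2$ and external information $I$ can be simulated, with additional error at most $\delta$, using $O_\delta\bigl((I+1)(\log C)^{O(1)}\bigr)$ bits.*

**Theorem D.2 (lifting [6]).** *Let $\mathrm{IP}_L$ be the inner product on $\mathbb F_2^L$. There are constants $c$ and $L_0$ such that, for every Boolean function $F$ on $k$ bits and every $L\ge\max\{c\log_2k,L_0\}$,*
$$R^{\rm dt}(F)=O\bigl(1+R_{1/4}(F\circ\mathrm{IP}_L)/L\bigr).$$

**Proof of Proposition 4.3.** Write $S=S_q(P)$, and let $F$ have $k$ variables.

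*Embedding a gadget.* On $\mathbb F_2^{L+1}\times\mathbb F_2^{L+1}$, define
$$g\bigl((x,x_0),(y,y_0)\bigr)=\langle x,y\rangle+x_0+y_0 .$$
This is a parity of $L+2$ terms. It has a binary AND–OR formula of depth $d$ over literals, which we pad to a complete tree with $q$ leaves. Since each crossing formula restricts to either binary gate, $T$ restricts to this tree.

At each remaining leaf, the owner of the literal supplies its value and the other player supplies $1$. Thus $P$ becomes a protocol for $F\circ g$, with inputs $U=(U_1,\dots,U_k)$, where $U_j=(X_j,Y_j)$.

Changing $X_j$ flips at most $q$ of Alice's original bits, and these sets are disjoint for different $j$. The same holds for Bob. By (3), the distance caused by changing both $X_j$ and $Y_j$ is at most the sum of the distances caused by changing each alone. So for any $U$ and $U'$,
$$\sum_jH^2\bigl(P_U,P_{U^{(j)}}\bigr)\le4S,\tag{12}$$
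where $U^{(j)}$ is $U$ with $U_j$ replaced by $U'_j$.

*Information at fixed gadget values.* Fix $z\in\{0,1\}^k$. Under the law $\mu_z$, let the $U_j$ be independent and uniform on $g^{-1}(z_j)$, a set of size $M=2^{2L+1}$. For $0\le r\le M$,
$$r\ln r-r+1\le(9+4\ln M)(\sqrt r-1)^2 .$$
Indeed, for $r\le4$ the left side is at most $(r-1)^2\le9(\sqrt r-1)^2$. For $r\ge4$ it is at most $r\ln M$, and $r\le4(\sqrt r-1)^2$.

Hence $\mathrm{KL}\le O(L)H^2$ whenever the likelihood ratio is at most $M$. This applies to $P_U$ and its average over $U_j$. Let $U'$ be an independent copy of $U$. Independence of the blocks, convexity and (12) give
$$I(U;\Pi)\le\sum_jI(U_j;\Pi\mid U_{-j})\le O(L)\sum_j\mathbb E\,H^2\bigl(P_U,P_{U^{(j)}}\bigr)=O(LS).\tag{13}$$

*A reference law independent of $z$.* Let $\bar P$ be the law of $\Pi$ when $X$ and $Y$ are independent and uniform. Because transcript probabilities factor,
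$$\frac{P_{X,Y}(\Pi)}{\bar P(\Pi)}=\varphi_\Pi(X)\,\psi_\Pi(Y),$$
where $\varphi_\Pi$ and $\psi_\Pi$ are probability densities with respect to the uniform measure.

Under $\mu_z$, each of $X$ and $Y$ is still uniform. Therefore $I(X;\Pi)-\mathbb E\ln\varphi_\Pi(X)$ is the mean divergence of the posterior of $X$ from the law with density $\varphi_\Pi$, and so it is nonnegative. The same holds for $Y$. By (13),
$$\mathbb E_{U\sim\mu_z}\mathrm{KL}(P_U\|\bar P)\le I(X;\Pi)+I(Y;\Pi)=O(LS)\quad\text{for every }z.\tag{14}$$

*Compression and lifting.* Take an input to $F\circ\mathrm{IP}_L$. In each block $(x,y)$, the players use fresh uniform public $u,v\in\mathbb F_2^L$ and $s\in\mathbb F_2$ to form
$$X_j=\bigl(x+u,\ \langle x,v\rangle+s\bigr),\qquad Y_j=\bigl(y+v,\ \langle u,y\rangle+\langle u,v\rangle+s\bigr).$$
The result has law $\mu_z$, where $z$ lists the inner products. Running $P$ on it computes $F\circ\mathrm{IP}_L$ with error $1/10$.

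Mutual information is at most the mean divergence from any fixed reference law. Applying this conditionally on the new public coins, (14) shows that the external information is $O(LS)$ under every input distribution. Theorem D.1 and Yao's minimax principle now give
$$R_{1/4}(F\circ\mathrm{IP}_L)\le(LS+1)(\log n)^{O(1)}.$$
Since $S>1/2$, Theorem D.2 completes the proof. ∎

## E Extracting uniform layers

**Lemma E.1.** *A formula with $k\ge m\ge2$ leaves restricts to $F(h_1,\dots,h_{k'})$, where $k'\ge k/(6m)$ and each $h_i$ has at least $m$ leaves. If $m=2$, each $h_i$ is a gate on two leaves whose original parents both have that gate's type.*

*Proof.* Call a node *heavy* if it has at least $m$ leaves below it, and *light* otherwise. Suppose there are $s$ minimal heavy nodes. Each has fewer than $2m$ leaves, and we take each as a group $h_i$.

Exactly $s-1$ nodes have two heavy children. The nodes with exactly one heavy child therefore form at most $2s-1$ maximal chains.

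In each chain, choose a gate type whose light children carry at least half of the chain's light leaves, and delete the other light children. The chain becomes a single associative gate. Bundle its light children greedily into groups of at least $m$ and fewer than $2m$ leaves, and delete the remainder, which has fewer than $m$ leaves.

If $u$ bundles are formed in total, then
$$k\le2ms+2\bigl(2mu+m(2s-1)\bigr)\le6m(s+u).$$
For $m=2$ the light nodes are single leaves, which gives the last assertion. ∎

**Proof of Lemma 5.1.**

(a) For any formula, the product of the sizes of its largest AND restriction and its largest OR restriction is at least its number of leaves. This follows by induction, since at each gate one of the two sizes adds and the other takes a maximum. Apply Lemma E.1 with $m=48^2$. Every group restricts to $\mathrm{AND}_{48}$ or $\mathrm{OR}_{48}$, and we keep the more frequent type.

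(b) Apply Lemma E.1 with $m=6\ell$. In any group, at least $3\ell$ leaves have parents of the same type, say AND. If two of them have an OR gate as their lowest common ancestor, their parents lie in different branches of that gate. The group then restricts to $(z_1\wedge z_2)\vee(z_3\wedge z_4)$. Otherwise it restricts to $\mathrm{AND}_{3\ell}$. The case of OR parents is dual. (This is the formula version of the classical fact that threshold graphs are split.) Keeping the most frequent of the four outcomes leaves at least $k/(144\ell)$ groups.

(c) Apply Lemma E.1 with $m=2$. In $f^\star$, each group computes $(x\wedge y)\vee(x'\wedge y')$ or its dual. In the first case, fixing $x'=y'=0$ gives $x\wedge y$, and fixing $y=x'=1$ gives $x\vee y'$. The dual case is symmetric. ∎
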